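\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\begin{document}

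\title[A Short Proof of the Favard Length Power Law]{A Short Proof of the
Favard Length Power Law for All Rational Product Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Favard length, self-similar sets, Riesz products, Bohr sets}
\subjclass[2020]{28A78, 28A80 (primary); 42B05 (secondary)}

\begin{abstract}
We give a short, self-contained proof that the Favard length of the
$L^{-N}$-neighbourhood of a purely $1$-unrectifiable, one-dimensional rational
product Cantor set in $\R^d$, $d\geq2$, is $O(N^{-\epsilon})$ for some
$\epsilon>0$. Marshall proved this under cyclotomic hypotheses on the digit
sets, and with a $\log\log N$ loss in the exponent when a mask polynomial has a
unimodular zero of infinite order. Neither restriction appears here. The
arithmetic part of the earlier proofs is replaced by a Bohr set with one
condition per coordinate for each long block of scales, and the combinatorial
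part by a stopping time and the Cauchy--Schwarz inequality. The same argument
gives the bound $N^{-1/(d+2)+u}$, for every $u>0$, for the $2^d$-corner Cantor
set. For the four-corner set this is $N^{-1/4+u}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq2$, write $\pi_\theta(x):=x\cdot\theta$ for $\theta\in\Sph$, and let
$\sigma$ be the rotation-invariant probability measure on $\Sph$. The
\emph{Favard length} of a bounded open or closed set $E\subset\R^d$ is
\[
 \Fav(E):=\int_{\Sph}|\pi_\theta(E)|\,d\sigma(\theta).
\]
If $E$ is compact, has finite length, and is purely $1$-unrectifiable, then
$\Fav(E)=0$ by the theorem of Besicovitch and Federer
\cite[Chapter 18]{MattilaBook}. The Favard length of its $\delta$-neighbourhood
$\cN_\delta(E)$ therefore tends to zero with $\delta$, and one would like to
know how fast. A bound by a negative power of $\log(1/\delta)$ is called a
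\emph{power law}.

Our main result, Theorem \ref{thm:main}, is a power law for rational product
Cantor sets with no arithmetic condition on the digits. We begin with the best
known example.

\subsection{The corner Cantor sets}
Replace $[0,1]^d$ by the $2^d$ cubes of side $2^{-d}$ in its corners, and
iterate. The limit $\cK_d^\infty$ is the \emph{$2^d$-corner Cantor set}.

\begin{theorem}\label{thm:corner}
For every $d\geq2$ and $u>0$, and all $N\geq1$,
\[
 N^{-1}\lesssim\Fav\bigl(\cN_{2^{-dN}}(\cK_d^\infty)\bigr)
 \lesssim_u N^{-1/(d+2)+u}.
\]
\end{theorem}

The lower bound is due to Mattila \cite{Mattila}. For $d=2$, Nazarov, Peres and
Volberg \cite{NPV} obtained the exponent $1/6-u$. Marshall \cite{Marshall}
raised it to $1/5-u$, and proved the upper bound with an unspecified positive
exponent for $d\geq3$.

\subsection{Earlier work on product sets}
{\L}aba and Zhai \cite{LZ} extended the method of \cite{NPV} to planar product
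sets having a projection of positive length. Bond, {\L}aba and Volberg
\cite{BLV} treated digit sets with at most six elements, by sorting the zeros
of the mask polynomials into classes. One class is confined to a small
exceptional set of frequencies, the \emph{set of small values}. For zeros that
are not roots of unity this uses Baker's theory, and it loses a factor
$\log\log N$ in the exponent. The other class has to be avoided by a large
difference set, the \emph{set of large values}, whose construction depends on
the structure of vanishing sums of roots of unity. Both the loss and the
restriction on the digits are discussed as open problems in \cite{BLV}.

{\L}aba and Marshall \cite{LM} constructed sets of large values for more digit
sets. Marshall \cite{Marshall}, using cardinality bounds from \cite{KLMS},
enlarged the class again and carried the theory to every dimension. Power laws
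for certain self-similar sets with rotations were recently obtained in
\cite{JMMR} by a different method.

\subsection{Summary of the method}
We keep the overall plan of \cite{NPV}. From that paper we take the counting
function, the marking of cubes at the first depth where a tall stack appears,
the propagation of stacks by self-similarity, the averaging over frequency
windows, and the estimate for the mass of a Riesz product on a short interval.
The use of Salem's positivity trick on a difference set comes from \cite{BLV}.
Telescoping products of sines are used in \cite{NPV}, and related cancellation
in \cite{LZ,BLV}. To our knowledge the following three steps are new, and they
account for the brevity of the proof.

\begin{enumerate}
\item The sets of large values in \cite{BLV,LM,Marshall} impose a condition at
every scale. Each condition must then be very cheap, and this is the source of
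the cyclotomic hypotheses. We find a single condition, of density about $1/r$,
that serves $r$ consecutive scales. For large $r$ its cost is negligible beside
the available room $L^r$. It handles rational and irrational zeros alike.

\item The only zeros left are $L$-adic rationals, and their contribution
telescopes to a power of one sine. A negative moment, computed in polar
coordinates, then replaces both the covering theory for small values and the
charts on the sphere.

\item The $L^2$ bound for the counting function is derived in
\cite{NPV,Marshall} from a geometric packing lemma and tail estimates for a
maximal function, followed in \cite{Marshall} by an absorption argument. We
absorb the $L^2$ norm directly, after one use of Cauchy--Schwarz, and need
neither ingredient.
\end{enumerate}

No result from the Favard length literature is assumed. Beyond elementary
analysis we use Plancherel's theorem and Weyl's equidistribution theorem.

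\subsection{Outline}
Section \ref{sec:statement} states the general results. Section
\ref{sec:counting} introduces the counting function, and Section
\ref{sec:moments} reduces a power law to a negative moment estimate. That
estimate is proved in Section \ref{sec:values}. Section \ref{sec:comb} contains
the combinatorial argument, which completes the proof of the main theorem.
Section \ref{sec:exponents} computes explicit exponents and is not needed for
the main theorem.

\section*{Notation}
\begin{itemize}
\item $\#A$ is the cardinality of a finite set, and $|E|$ is the Lebesgue
measure of $E\subset\R$.
\item $e(x):=e^{2\pi ix}$, and $\|x\|$ is the distance from $x\in\R$ to $\Z$.
\item $X\lesssim Y$ means $X\leq CY$. Constants may depend on $d$, the digit
sets, and the fixed exponents $s,t,\lambda,\epsilon,u$. They never depend on
the direction $\theta$, on a depth or scale, or on the threshold $K$.
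\item $c_*:=1/(3\sqrt d)$.
\end{itemize}

\section{Rational Product Cantor Sets and the Main Estimate}
\label{sec:statement}

Throughout, $L\geq4$ is an integer and
$A_1,\ldots,A_d\subset\{0,\ldots,L-1\}$ satisfy
\begin{equation}\label{eq:standing}
 (\#A_1)\cdots(\#A_d)=L,\qquad
 \#A_i\geq2\ \text{ for at least two indices }i.
\end{equation}
In particular, $\#A_i\leq L/2$ for every $i$. Put
$\cA:=A_1\times\cdots\times A_d$. To a word
$\omega=(\alpha_1,\ldots,\alpha_n)\in\cA^n$ of length $|\omega|=n\geq0$ we
attach the point and the cube
\[
 z_\omega:=\sum_{k=1}^nL^{-k}\alpha_k,\qquad
 Q_\omega:=z_\omega+[0,L^{-n}]^d.
\]
If $\tau$ is a prefix of $\omega$, then $Q_\omega\subset Q_\tau$.

\begin{definition}
The \textbf{Cantor iterates} are $\cS^n:=\bigcup_{|\omega|=n}Q_\omega$, and the
\textbf{rational product Cantor set} is $\cS^\infty:=\bigcap_n\cS^n$. The
\textbf{mask polynomials} are $A_i(X):=\sum_{a\in A_i}X^a$.
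\end{definition}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:standing}. There is an $\epsilon\in(0,1)$, depending only on
$d$ and the digit sets, such that
\[
 \Fav\bigl(\cN_{L^{-N}}(\cS^\infty)\bigr)\lesssim N^{-\epsilon}
 \qquad\text{for all }N\geq1.
\]
\end{theorem}

This contains the main theorem of \cite{Marshall}. That theorem assumes, in
addition to \eqref{eq:standing}, that each $A_i$ has at most ten elements, or
satisfies a two-prime condition on its cyclotomic divisors, or has a fibered
subset. Its conclusion is the bound $N^{-\epsilon}$ when all unimodular zeros
of the mask polynomials are roots of unity, and the weaker bound
$N^{-\epsilon/\log\log N}$ otherwise.

We also recover the explicit exponent of \cite{Marshall} for zero-free digit
sets.

\begin{theorem}\label{thm:zerofree}
Assume \eqref{eq:standing}, and suppose that $\mu_i:=\min_{|z|=1}|A_i(z)|>0$
for every $i$. Put $D:=\sum_i\log_L(\#A_i/\mu_i)$. Then, for every $u>0$,
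\[
 \Fav\bigl(\cN_{L^{-N}}(\cS^\infty)\bigr)\lesssim_u N^{-1/(2D+1)+u}.
\]
\end{theorem}

Each component of $\pi_\theta(\cS^N)$ has length at least $L^{-N}$, so its
$L^{-N}$-neighbourhood is at most three times as long. Also, each cube
$Q_\omega$ meets $\cS^\infty$, so
$\cS^{N+d}\subset\cN_{L^{-N}}(\cS^\infty)$. Hence
\begin{equation}\label{eq:compare}
 \Fav(\cS^{N+d})\leq\Fav\bigl(\cN_{L^{-N}}(\cS^\infty)\bigr)
 \leq3\Fav(\cS^N),
\end{equation}
and we work with the iterates from now on.

\section{The Counting Function and its Fourier Transform}\label{sec:counting}

\subsection{Energy and propagation}
Fix $\theta\in\Sph$ and let $\ell:=\sum_i|\theta_i|\in[1,\sqrt d]$. The
interval $I_\omega:=\pi_\theta(Q_\omega)$ has length $\ell L^{-|\omega|}$.
Define the \textbf{counting function} and the \textbf{energy} by
\[
 f_n:=\sum_{|\omega|=n}\mathbf 1_{I_\omega},\qquad
 \cE_N(\theta):=\max_{0\leq n\leq N}\|f_n\|_2^2 .
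\]
Note that $\int f_n=\ell$. Large energy at one depth forces a small projection
at later depths.

\begin{proposition}[Propagation]\label{prop:comb}
Let $K\geq4\sqrt d$ and $M\geq N\geq1$. If $\cE_N(\theta)>K$, then
\[
 |\pi_\theta(\cS^M)|\leq\frac{12d}{K}
 +\sqrt d\,\exp\Bigl(-\frac{\lfloor M/N\rfloor}{LK}\Bigr).
\]
\end{proposition}

The proof is in Section \ref{sec:comb} and uses nothing from the intervening
sections. Our task until then is to show that few directions have small energy.

\subsection{Riesz products}
For $x\in\R$, put
\[
 \phi_i(x):=\frac{A_i(e(x))}{\#A_i},\qquad
 F_i(x):=\prod_{k\geq1}|\phi_i(L^{-k}x)|,\qquad
 w_{i,n}(x):=\prod_{k=0}^{n-1}\bigl(\#A_i\,|\phi_i(L^kx)|^2\bigr).
\]
For $\zeta\in\R^d$, put $F(\zeta):=\prod_iF_i(\zeta_i)$ and
$w_n(\zeta):=\prod_iw_{i,n}(\zeta_i)$. Since $\prod_i\#A_i=L$,
\begin{equation}\label{eq:identities}
 w_n(\zeta)=L^{-n}\Bigl|\sum_{|\omega|=n}e(L^nz_\omega\cdot\zeta)\Bigr|^2,
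 \qquad
 w_n(\zeta)F(\zeta)^2=L^nF(L^n\zeta)^2 .
\end{equation}
The function $F_i$ is the modulus of the Fourier transform of a probability
measure on $[0,1]$, namely the law of $\sum_kL^{-k}a_k$ with independent
uniform digits $a_k\in A_i$. So $F_i\leq1$, its zero set is countable, and
centring the measure at $1/2$ shows that
\begin{equation}\label{eq:nearzero}
 F_i(x)\geq\cos\pi x\geq\tfrac12\qquad(|x|\leq\tfrac13).
\end{equation}

By Plancherel's theorem and the first identity in \eqref{eq:identities},
\[
 \|f_n\|_2^2=L^n\int_\R|\widehat{f_n}(L^n\xi)|^2\,d\xi
 =\int_\R w_n(\xi\theta)\Bigl(\frac{\sin\pi\ell\xi}{\pi\xi}\Bigr)^2d\xi .
\]
For $|\xi|\leq c_*$ the last factor is at least $(2/\pi)^2>1/3$. Using also
the second identity and $F\leq1$, we obtain
\begin{equation}\label{eq:plancherel}
 \int_{|\xi|\leq c_*L^n}F(\xi\theta)^2\,d\xi
 \leq\int_{|\xi|\leq c_*}w_n(\xi\theta)\,d\xi
 \leq3\|f_n\|_2^2 .
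\end{equation}

\section{From Negative Moments to Power Laws}\label{sec:moments}

In a direction of small energy, most of the mass of $w_n$ has to lie where $F$
is very small, for typical $n$. A negative moment of $F$ limits how many such
directions there can be.

\begin{definition}
A bounded Borel set $B\subset\R^d$ is \textbf{$K$-thick} if, for every
$\theta\in\Sph$, there is a measurable $\Gamma\subset\R$ with $|\Gamma|\geq6K$
such that $(\xi-\xi')\theta\in B$ for all $\xi,\xi'\in\Gamma$. For $s>0$, its
\textbf{negative moment} is
\[
 \cI_s(B):=\sup_{n\geq0}\int_{B\cap\{|\zeta|>c_*\}}
 w_n(\zeta)F(\zeta)^{-s}|\zeta|^{1-d}\,d\zeta .
\]
\end{definition}

\begin{proposition}\label{prop:exceptional}
Let $1\leq m\leq N$ be integers, and let $B\subset\{|\zeta|\leq c_*L^m\}$ be
$K$-thick. Then
\[
 \sigma\{\theta:\cE_{2N}(\theta)\leq K\}
 \lesssim\frac{\cI_s(B)}{K}\Bigl(\frac mN\Bigr)^{s/2}.
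\]
\end{proposition}

\begin{proof}
Fix $\theta$ with $\cE_{2N}(\theta)\leq K$, and take $\Gamma$ from the
definition. Expanding $w_n$ by \eqref{eq:identities} and keeping the diagonal
terms gives
\begin{align*}
 |\Gamma|\int_{\{\xi:\,\xi\theta\in B\}}w_n(\xi\theta)\,d\xi
 &\geq\int_\Gamma\int_\Gamma w_n\bigl((\xi-\xi')\theta\bigr)\,d\xi\,d\xi'\\
 &=L^{-n}\sum_{|\omega|=|\tau|=n}
 \Bigl|\int_\Gamma e\bigl(L^n(z_\omega-z_\tau)\cdot\xi\theta\bigr)\,d\xi\Bigr|^2
 \geq|\Gamma|^2 .
\end{align*}
Let $\Omega:=\{\xi:|\xi|>c_*,\ \xi\theta\in B\}$ and
$W:=\frac1N\sum_{n=0}^{N-1}w_n$. By \eqref{eq:plancherel}, deleting
$[-c_*,c_*]$ costs at most $3K$ for each $n<N$. Hence
\[
 \int_\Omega W(\xi\theta)\,d\xi\geq3K .
\]
On the other hand, the windows $c_*L^n<|\xi|\leq c_*L^{n+m}$, $0\leq n<N$, lie
in $|\xi|\leq c_*L^{2N}$ and cover each point at most $m$ times. So
\eqref{eq:identities} and \eqref{eq:plancherel} give
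\[
 \int_\Omega W(\xi\theta)F(\xi\theta)^2\,d\xi
 \leq\frac1N\sum_{n=0}^{N-1}\int_{c_*L^n<|\xi|\leq c_*L^{n+m}}
 F(\xi\theta)^2\,d\xi
 \leq\frac{3Km}{N}.
\]
Thus the part of $\Omega$ where $F^2>2m/N$ has $W$-mass at most $3K/2$, and
the rest has $W$-mass at least $3K/2$. Consequently,
\[
 \int_\Omega W(\xi\theta)F(\xi\theta)^{-s}\,d\xi
 \geq K\Bigl(\frac N{2m}\Bigr)^{s/2}.
\]
In polar coordinates, the integral of the left side over all $\theta\in\Sph$
is at most a dimensional constant times $\cI_s(B)$. The result follows from
Markov's inequality.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $s>0$ and $\lambda\geq0$. Suppose that for every $K\geq2$ there is a
$K$-thick set $B\subset\{|\zeta|\leq c_*L^m\}$ with
\[
 1\leq m\lesssim\log K,\qquad \cI_s(B)\lesssim K^{1+\lambda s/2}.
\]
Then $\Fav(\cS^M)\lesssim M^{-\epsilon}$ whenever
$0<\epsilon<\min\{s/2,\,1/(1+\lambda)\}$.
\end{corollary}

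\begin{proof}
We may assume that $M$ is large. For $4\sqrt d\leq K\leq M^\epsilon$, put
\[
 N:=\Bigl\lfloor\frac{M}{2\lceil LK\log K\rceil}\Bigr\rfloor
 \gtrsim\frac{M}{K\log M}.
\]
Since $\epsilon<1$, we have $m\leq N$. If $\cE_{2N}(\theta)>K$, then
Proposition \ref{prop:comb}, with $2N$ in place of $N$, gives
$|\pi_\theta(\cS^M)|\leq13d/K$. By Proposition \ref{prop:exceptional},
\[
 \sigma\{\theta:|\pi_\theta(\cS^M)|>13d/K\}
 \lesssim(\log M)^s\bigl(K^{1+\lambda}/M\bigr)^{s/2}.
\]
All projections have length at most $\sqrt d$, so summing over dyadic $K$ gives
\[
 \Fav(\cS^M)\lesssim M^{-\epsilon}
 +(\log M)^{s+1}\max_{1\leq K\leq M^\epsilon}
 K^{-1}\bigl(K^{1+\lambda}/M\bigr)^{s/2}.
\]
The maximum is attained at $K=1$ or at $K=M^\epsilon$. By the two restrictions
on $\epsilon$, both values are smaller than $M^{-\epsilon}$ by a positive
power of $M$.
\end{proof}

\section{Small Values and Large Values}\label{sec:values}

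We now construct a thick set on which $F$ is bounded below by a product of
sines.

\subsection{Small values of a sine}
The weights $w_{i,n}$ cannot concentrate near finitely many points.

\begin{lemma}\label{lem:sine}
The function $w_{i,n}$ is $1$-periodic with mean one. If $q\geq1$ is an
integer and $0<t<1-\log_L\#A_i$, then
\[
 \sup_{n\geq0}\int_0^1w_{i,n}(x)\,|\sin\pi qx|^{-t}\,dx<\infty .
\]
\end{lemma}

\begin{proof}
The function $(\#A_i)^nw_{i,n}$ is the squared modulus of a sum of $(\#A_i)^n$
exponentials whose frequencies $\sum_{k<n}a_kL^k$ are distinct integers. This
gives the first claim. Bounding the first $j$ factors trivially, we have
\[
 w_{i,n}(x)\leq(\#A_i)^j\,w_{i,\max\{n-j,0\}}(L^jx)\qquad(j\geq0).
\]
So $w_{i,n}$ has integral at most $(\#A_i/L)^j$ over any interval of length
$L^{-j}$. The subset of $[0,1]$ where $L^{-j-1}<|\sin\pi qx|\leq L^{-j}$ is
covered by $O_q(1)$ such intervals, and
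$\sum_jL^{jt}(\#A_i/L)^j$ converges.
\end{proof}

\subsection{One condition for many scales}
Let $Z$ be the set of real zeros $z$ of $\phi_1\cdots\phi_d$ such that
$L^jz\notin\Z$ for all $j\geq0$. It is $1$-periodic and finite modulo $1$.
Since $\phi_i(0)=1$, we can fix $q=L^b$, with $b\geq1$ an integer, so that all
the other real zeros lie in $q^{-1}\Z\setminus\Z$. Then
\begin{equation}\label{eq:onescale}
 |\phi_i(y)|\gtrsim
 \Bigl(\min\{1,\dist(y,Z)\}\,\Bigl|\frac{\sin\pi qy}{\sin\pi y}\Bigr|\Bigr)^L
 \qquad(y\in\R),
\end{equation}
where the minimum is $1$ if $Z$ is empty. Indeed, the right side is bounded
and $1$-periodic, and it is $O(|y-z|^L)$ at every zero $z$ of $\phi_i$. These
zeros have order less than $L$, because $A_i(X)$ has degree less than $L$.

\begin{lemma}\label{lem:separate}
There are positive integers $r,P,\beta$ such that $L^r\geq2P^d$ and
\[
 \|\beta L^jz\|\geq2/P\qquad\text{for all }z\in Z\text{ and }1\leq j\leq r.
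\]
\end{lemma}

\begin{proof}
Let $n_0$ be the number of points of $Z$ modulo $1$, and let $T\geq1$ be a
common denominator of its rational points. Put $P:=2T+4n_0r$, and take $r$ so
large that $L^r\geq2P^d$. We look for $\beta$ of the form $1+Tk$, $k\geq1$.

If $z\in Z$ is rational, then $\beta L^jz$ is congruent modulo $1$ to
$L^jz\in T^{-1}\Z\setminus\Z$. So $\|\beta L^jz\|\geq1/T\geq2/P$ for every $k$.
If $z$ is irrational, then the sequence $(1+Tk)L^jz$, $k\geq1$, is
equidistributed modulo $1$ by Weyl's theorem \cite{Weyl}. The values of $k$
that fail for the pair $(z,j)$ therefore have density $4/P$. There are at most
$n_0r$ pairs and $4n_0r/P<1$, so some $k$ works for all of them.
\end{proof}

Fix $r,P,\beta$ from now on. For an integer $h\geq1$, define the Bohr set
\[
 B_h:=\bigl\{\zeta\in\R^d:\ |\zeta|\leq c_*L^{rh},\ \
 \|\beta L^{-r\nu}\zeta_i\|\leq1/P\ \text{ for }1\leq i\leq d,\ 0\leq\nu<h\bigr\}.
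\]

\begin{lemma}\label{lem:bohr}
The set $B_h$ is $K$-thick whenever $c_*2^h\geq6K$. Moreover, there is a
constant $C\geq1$, independent of $h$, such that
\begin{equation}\label{eq:large}
 F_i(\zeta_i)\geq C^{-h}\,|\sin\pi q\zeta_i|^{bL}
 \qquad(\zeta\in B_h,\ 1\leq i\leq d).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta$, and cut $[0,1)$ into $P$ equal intervals. Sort the points
$\xi\in[0,c_*L^{rh}]$ according to the intervals that contain the fractional
parts of the $dh$ numbers $\beta L^{-r\nu}\theta_i\xi$. There are $P^{dh}$
classes, so one class $\Gamma$ has measure at least
$c_*(L^r/P^d)^h\geq c_*2^h$. If $\xi,\xi'\in\Gamma$, then
$(\xi-\xi')\theta\in B_h$. This proves the first claim.

Now let $\zeta\in B_h$ and $x:=\zeta_i$. We may assume that
$\sin\pi qx\neq0$. Given $1\leq k\leq rh$, write $k=r\nu+j$ with $0\leq\nu<h$
and $1\leq j\leq r$. For every $z\in Z$,
\[
 \beta L^j\,|L^{-k}x-z|\geq\|\beta L^jz\|-\|\beta L^{-r\nu}x\|\geq1/P .
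\]
So $\dist(L^{-k}x,Z)\geq1/(\beta PL^r)$, which is a fixed constant. Put
\[
 g(y):=\prod_{j=0}^{b-1}|\sin\pi L^jy|,\qquad\text{so that}\qquad
 \Bigl|\frac{\sin\pi qy}{\sin\pi y}\Bigr|=\frac{g(Ly)}{g(y)} .
\]
By \eqref{eq:nearzero} and \eqref{eq:onescale}, there is a constant $c>0$ with
\[
 F_i(x)=F_i(L^{-rh}x)\prod_{k=1}^{rh}|\phi_i(L^{-k}x)|
 \geq\frac{c^{rh}}2\prod_{k=1}^{rh}
 \Bigl(\frac{g(L^{1-k}x)}{g(L^{-k}x)}\Bigr)^L
 =\frac{c^{rh}}2\Bigl(\frac{g(x)}{g(L^{-rh}x)}\Bigr)^L .
\]
Finally, $g\leq1$. Also $g(x)\geq(|\sin\pi qx|/q)^b$, because
$|\sin ny|\leq n|\sin y|$ for positive integers $n$. This gives
\eqref{eq:large}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $s>0$ with $bLs<\log_L2$. As $\#A_i\leq L/2$, Lemma \ref{lem:sine} applies
with $t=bLs$ in every coordinate. Given $K\geq2$, let $h$ be the least integer
with $c_*2^h\geq6K$, and put $m:=rh\lesssim\log K$. Then $B_h$ is $K$-thick.
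By \eqref{eq:large}, periodicity, and Lemma \ref{lem:sine},
\[
 \cI_s(B_h)\lesssim C^{dhs}\sup_n\prod_{i=1}^d
 \int_{-L^m}^{L^m}w_{i,n}(x)\,|\sin\pi qx|^{-bLs}\,dx
 \lesssim(C^sL^r)^{dh}.
\]
Since $2^h\lesssim K$, this is $\lesssim K^{1+\lambda s/2}$ for some fixed
$\lambda\geq0$. Corollary \ref{cor:criterion} and \eqref{eq:compare} give the
theorem.
\end{proof}

\section{The Combinatorial Argument}\label{sec:comb}

\begin{proof}[Proof of Proposition \ref{prop:comb}]
Write $\cE:=\cE_N(\theta)>K$ and $H:=K/(2\ell)\geq2$. Call a word $\omega$
\emph{crowded} if $f_{|\omega|}(x)\geq H$ for some $x\in I_\omega$. Let $\cM$
be the set of crowded words of length at most $N$ that have no crowded proper
prefix. Then
\[
 p:=\sum_{\omega\in\cM}L^{-|\omega|}
\]
is the proportion of words of length $N$ that have a crowded prefix. We shall
use twice that the map $y\mapsto\pi_\theta(z_\tau)+L^{-|\tau|}y$ sends
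$I_\omega$ onto $I_{\tau\omega}$ for all words $\tau,\omega$.

\medskip\noindent\emph{Step 1: $p\geq1/(LK)$.}
Choose $n\leq N$ with $\|f_n\|_2^2=\cE$. For $|\omega|\leq n$, let
$f_n^\omega$ be the part of the sum defining $f_n$ that comes from words with
prefix $\omega$, and set $f_n^\omega:=0$ if $|\omega|>n$. In the first case
$f_n^\omega$ is a rescaled copy of $f_{n-|\omega|}$. So in both cases
\[
 \|f_n^\omega\|_2^2\leq L^{-|\omega|}\cE .
\]

Suppose that $f_n(x)\geq H$, and let $k\leq n$ be least with $f_k(x)\geq H$.
Then $k\geq1$ and $f_k(x)\leq Lf_{k-1}(x)<LH$. Every word of length $n$ whose
interval contains $x$ extends one of the $f_k(x)$ words of length $k$ whose
intervals contain $x$. Each of the latter is crowded, and so has exactly one
prefix in $\cM$. Therefore $f_n(x)=\sum_{\omega\in\cM}f_n^\omega(x)$, and fewer
than $LH$ terms of this sum are nonzero. We apply Cauchy--Schwarz at such
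points, and use $f_n^2\leq Hf_n$ at all other points. This gives
\[
 f_n^2\leq Hf_n+LH\sum_{\omega\in\cM}(f_n^\omega)^2 .
\]
Integrating, we get $\cE\leq H\ell+LHp\,\cE$. Since $H\ell=K/2<\cE/2$, it
follows that $p>1/(2LH)\geq1/(LK)$.

\medskip\noindent\emph{Step 2: words of length $M$ with no crowded prefix.}
If $\omega$ is crowded, then so is $\tau\omega$ for every $\tau$. So if a word
of length $M$ has no crowded prefix, then none of its first
$J:=\lfloor M/N\rfloor$ blocks of $N$ letters has one. The proportion of such
words is at most $(1-p)^J$. Their intervals have total length at most
\[
 \ell(1-p)^J\leq\sqrt d\,e^{-J/(LK)} .
\]

\medskip\noindent\emph{Step 3: the remaining words.}
Their intervals are covered by the $I_\omega$ with $\omega$ crowded and
$|\omega|\leq M$. For such an $\omega$, the concentric triple $3I_\omega$
contains $I_\tau$ for at least $H$ words $\tau$ of length $|\omega|$. The
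extensions of each $\tau$ to length $M$ contribute $|I_\tau|=|I_\omega|$ to the
integral of $f_M$ over $3I_\omega$. Hence
\[
 |3I_\omega|\leq\frac3H\int_{3I_\omega}f_M .
\]
Every finite family of intervals has a subfamily with the same union that
covers each point at most twice. So the union of these triples has measure at
most $6\ell/H=12\ell^2/K\leq12d/K$. Adding the bounds from Steps 2 and 3
proves the proposition.
\end{proof}

\section{Explicit Exponents}\label{sec:exponents}

For the two special families a ball can serve as the thick set.

\begin{lemma}\label{lem:ball}
Let $s>0$ and $\kappa_1,\ldots,\kappa_d\geq0$, and put
$\kappa:=\sum_i\kappa_i$. Suppose that
\begin{equation}\label{eq:coordinate}
 \int_0^{L^j}w_{i,n}(x)F_i(x)^{-s}\,dx\lesssim L^{j(1+\kappa_is)}
 \qquad(1\leq i\leq d,\ \ j,n\geq0).
\end{equation}
Then $\Fav(\cS^M)\lesssim M^{-\epsilon}$ whenever
$0<\epsilon<\min\{s/2,\,1/(1+2\kappa)\}$.
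\end{lemma}

\begin{proof}
Let $m$ be least with $c_*L^m\geq6K$. The ball $B=\{|\zeta|\leq c_*L^m\}$ is
$K$-thick, with $\Gamma=[0,c_*L^m]$. The integrands in \eqref{eq:coordinate}
are even, so the shell $c_*L^{j-1}<|\zeta|\leq c_*L^j$ contributes
$\lesssim L^{j(1-d)}L^{j(d+\kappa s)}$ to $\cI_s(B)$. Summing over
$1\leq j\leq m$ gives $\cI_s(B)\lesssim K^{1+\kappa s}$. Now apply Corollary
\ref{cor:criterion} with $\lambda=2\kappa$.
\end{proof}

\subsection{Zero-free digit sets}

\begin{proof}[Proof of Theorem \ref{thm:zerofree}]
Put $\kappa_i:=\log_L(\#A_i/\mu_i)$, so that $|\phi_i|\geq L^{-\kappa_i}$. By
\eqref{eq:nearzero}, $F_i\geq\frac12L^{-(j+1)\kappa_i}$ on $[0,L^j]$. Since
$w_{i,n}$ has mean one, \eqref{eq:coordinate} holds with $s=2$. The theorem
follows from Lemma \ref{lem:ball} and \eqref{eq:compare}.
\end{proof}

\begin{remark}
The planar examples of \cite{Marshall} in bases $25$ and $36$ are instances of
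Theorem \ref{thm:zerofree}. Their exponents come from the numerical bounds for
$\mu_i$ verified there, which we do not repeat.
\end{remark}

\subsection{The corner sets}
The gain over \cite{NPV,Marshall} in the Fourier estimate comes from averaging
the function $G$ below, instead of bounding it by $1$.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:corner}]
Here $L=2^d$ and $A_i=\{0,L-1\}$. With $q:=L-1$, we have
$|\phi_i(x)|=|\cos\pi qx|$. Put $G(x):=\prod_{\nu=1}^{d-1}F_i(2^\nu x)$. By
the classical product formula for the sine,
\[
 F_i(x)G(x)=\prod_{k\geq1}|\cos(2^{-k}\pi qx)|
 =\frac{|\sin\pi qx|}{\pi q|x|}.
\]
So $F_i(x)^{-1}\lesssim L^jG(x)/|\sin\pi qx|$ for almost every $x\in[0,L^j]$.

Keep only the first $j$ factors of each $F_i(2^\nu x)$ and expand. This gives
\[
 G(x)\leq\frac1{\#V}\Bigl|\sum_{v\in V}e(qvL^{-j}x)\Bigr|,
\]
where $V$ is the set of integers in $[0,L^j)$ whose base-$L$ digits are all
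even. We have $\#V=(L/2)^j=L^{j(d-1)/d}$, and the numbers $qv$ are distinct
modulo $L^j$. By orthogonality on $\Z/L^j\Z$, for every real $y$,
\[
 L^{-j}\sum_{k=0}^{L^j-1}G(y+k)^2\leq L^{-j(d-1)/d}.
\]
Let $0<s<1-1/d$. By H\"older's inequality,
$\sum_kG(y+k)^s\leq L^{j(1-s(d-1)/(2d))}$. Since $w_{i,n}$ and $|\sin\pi qx|$
are $1$-periodic, Lemma \ref{lem:sine} now gives
\[
 \int_0^{L^j}w_{i,n}F_i^{-s}\,dx
 \lesssim L^{js}\int_0^1\frac{w_{i,n}(y)}{|\sin\pi qy|^s}
 \sum_{k=0}^{L^j-1}G(y+k)^s\,dy
 \lesssim L^{j(1+s(d+1)/(2d))}.
\]
This is \eqref{eq:coordinate} with $2\kappa=d+1$. Taking $s$ close to $1-1/d$
in Lemma \ref{lem:ball}, we obtain every exponent below
\[
 \min\Bigl\{\frac{d-1}{2d},\,\frac1{d+2}\Bigr\}=\frac1{d+2}. \qedhere
\]
\end{proof}

For completeness we include the standard energy proof of Mattila's bound.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:corner}]
Since $\int f_N\geq1$, Cauchy--Schwarz in $x$ and then in $\theta$ gives
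\[
 1\leq\Fav(\cS^N)\int_{\Sph}\|f_N\|_2^2\,d\sigma .
\]
For distinct words $\omega,\tau$ of length $N$, we have
$|z_\omega-z_\tau|\geq L^{-N}$. The intervals $I_\omega$ and $I_\tau$ meet only
for a set of directions of measure $\lesssim L^{-N}/|z_\omega-z_\tau|$. Given
$\omega$ and $0\leq k\leq N$, there are $O(L^{N-k})$ words $\tau$ with
$|z_\omega-z_\tau|\leq\sqrt d\,L^{-k}$, because the cubes of generation $k$ are
distinct cubes of a grid. So, on average over $\theta$, each $I_\omega$ meets
$O(N)$ intervals $I_\tau$. It follows that
$\int\|f_N\|_2^2\,d\sigma\lesssim N$, and \eqref{eq:compare} finishes the
proof.
\end{proof}

\section*{Further Questions}
Sections \ref{sec:counting}, \ref{sec:moments} and \ref{sec:comb} make no
essential use of the product structure. It matters in Section
\ref{sec:values}, where each factor has finitely many zeros modulo $1$. We do
not know how to construct a suitable thick set for a general planar
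self-similar set without rotations, where the best bound known to us is
$\exp(-c\sqrt{\log N})$, due to Bond and Volberg \cite{BV}. For the four-corner
set, the two restrictions on $\epsilon$ in Corollary \ref{cor:criterion} both
stop at $1/4$ in our calculation. This is the exponent beyond which the authors
of \cite{NPV} expected new ideas to be needed.

\end{document}
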